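\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}
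\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ld}{ld}

\title[Finite generation and Bernstein's inequality]{Finite generation and Bernstein's inequality for $D$-simple graded rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a normal graded domain in characteristic zero is a simple module over its ring of differential operators, then this ring of operators is finitely generated and Noetherian. Its associated graded ring is the ring of functions on the cotangent bundle of the smooth locus, and has terminal symplectic singularities. We deduce that a graded domain is a Bernstein algebra precisely when its ring of differential operators is simple. The same characterization holds in prime characteristic, where we also show that simplicity forces finite $F$-representation type.
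\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a finitely generated domain $R$ over a field $k$, write $D_R$ for the ring of $k$-linear differential operators. When $R$ is smooth and $k$ has characteristic zero, the theory of $D_R$-modules rests on two facts. The ring $\gr D_R$ is the coordinate ring of the cotangent bundle, so that $D_R$ is finitely generated and Noetherian. Moreover, \emph{Bernstein's inequality} holds: no nonzero $D_R$-module has dimension less than $\dim R$. Both facts fail for the cone over a smooth plane cubic \cite{BGG}.

For singular rings, these properties have been established one family at a time. Finite generation is known for invariants of finite groups \cite{Kan}, of tori \cite{Mus}, and of many reductive groups \cite{LS,Sch}, and the Noetherian property for Braverman--Kazhdan spaces \cite{Hsu}. In each case a group action supplies the operators. Building on work of Bavula \cite{Bav}, \`Alvarez Montaner, Hern\'andez, Jeffries, N\'u\~nez-Betancourt, Teixeira, and Witt \cite{AHJNTW} introduced \emph{Bernstein algebras}, a class of graded rings with Bernstein's inequality and a theory of holonomic modules. They showed that it contains the invariants of finite groups in characteristic zero, and the strongly $F$-regular rings with finite $F$-representation type (FFRT). Jeffries and Lieberman \cite{JL} added the Segre products of two polynomial rings.

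We show that for graded rings both properties follow from simplicity, with no group action and no description of the operators. Recall that $R$ is \emph{$D$-simple} if it is a simple $D_R$-module, that is, if every nonzero element of $R$ is sent to $1$ by some differential operator.

\begin{theoremx}[See Theorems~\ref{fg} and~\ref{quant}, and Corollary~\ref{corA}]\label{A}
Let $R$ be a $D$-simple normal graded domain over an algebraically closed field of characteristic zero, and let $U$ be the smooth locus of $\Spec R$.
\begin{enumerate}
\item[(a)] The ring $D_R$ is a finitely generated algebra, and is left and right Noetherian.
\item[(b)] We have $\gr D_R=\cO(T^*U)$. This algebra is finitely generated, and its spectrum has terminal symplectic singularities.
\item[(c)] The ring $R$ has rational singularities and is of klt type.
\end{enumerate}
\end{theoremx}

For instance, Theorem~\ref{A} applies to every graded direct summand of a polynomial ring, as such rings are normal and $D$-simple \cite{Smi}. It is also the main ingredient in a characterization of Bernstein algebras.

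\begin{theoremx}[See Theorems~\ref{B0} and~\ref{Bp}]\label{B}
A graded domain $R$ over a perfect field is a Bernstein algebra if and only if $D_R$ is a simple ring. In prime characteristic, these conditions imply that $R$ has FFRT.
\end{theoremx}

By \cite[Sections~3 and~4]{AHJNTW}, simplicity of $D_R$ therefore gives Bernstein's inequality. It also gives finite length for all localizations $R_f$ and local cohomology modules $H^i_I(R)$, and, in characteristic zero, a Bernstein--Sato polynomial for every nonzero $f\in R$. The last assertion of Theorem~\ref{B} is a converse to the theorem of Smith and Van den Bergh \cite{SVdB} that strong $F$-regularity and FFRT make $D_R$ simple.

The proof of Theorem~\ref{A} centers on the Liouville form $\theta$ of $T^*U$. We show that $\theta$ has no pole along any divisor on which all global functions of $T^*U$ are regular. Modulo a prime $p$, crystalline differential operators form an Azumaya algebra whose Brauer class is given by $\theta$. A pole makes this class ramify, and this bounds the size of the matrix algebras that these operators can induce on $R$ (Proposition~\ref{ram}). On the other hand, $D$-simplicity produces large matrix algebras in characteristic zero, and a height estimate shows that they remain large modulo a suitable prime (Theorem~\ref{liouville}). The minimal model program then gives finite generation of $\cO(T^*U)$, and an obstruction argument lifts every symbol to an operator.

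The ring $\cO(T^*U)$ was shown to have symplectic singularities for the basic affine space by Gannon \cite{Gan}, and for quasi-affine horospherical spaces by Fu and Liu \cite{FL1}, who also study the symbol map for orbit spaces \cite{FL2}. Part (c) settles, for graded rings, Mallory's question of whether a $D$-simple ring of log canonical type is of klt type \cite[Remark~8.5]{Mal}, and does not need the log canonical hypothesis. Kim \cite{Kim} obtains this conclusion for the generic fiber of a family with a dense set of fibers of klt type. Our passage from Theorem~\ref{A} to Theorem~\ref{B} uses Losev's Bernstein inequality \cite{Los} and the two-sided functional equations introduced in \cite{JL}. The Azumaya algebra and its Brauer class are described in \cite{BMR,BB}; for earlier applications to characteristic zero see \cite{BKo,Bit}. The grading is essential to our method, and we do not know whether Theorem~\ref{A} holds without it.

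\section{Differential operators and symbols}

This section fixes notation and collects some elementary reductions. The letter $C$ denotes a constant that may change from line to line, and a product of subspaces of a ring denotes the span of the products.

\subsection{Bernstein algebras}

\begin{convention}\label{conv}
A \emph{graded domain} is a domain $R=k[z_1,\dots,z_N]/(h_1,\dots,h_b)$ of dimension $d\ge1$, where the $z_i$ have positive degree and the $h_l$ are homogeneous. Its fraction field is $K$, and we regard $D_R$ as the ring of operators in $D_K$ that preserve $R$. We fix an integer $a>\max_i\deg z_i$. The \emph{weight} of a homogeneous operator $\delta$ is $\deg\delta+a\ord\delta$. The \emph{Bernstein filtration} $\cB^n$ is spanned by the homogeneous operators of weight at most $n$. The elements of $\cB^n$ have order at most $n$.
\end{convention}

\begin{definition}[{\cite[Definitions~3.1 and~4.27]{AHJNTW}}]
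The ring $D_R$ is \emph{linearly simple} if there is $C$ such that $1\in\cB^{Cn}\delta\,\cB^{Cn}$ for all $n$ and all nonzero $\delta\in\cB^n$. If moreover $0<\limsup_n n^{-2d}\dim_k\cB^n<\infty$, then $R$ is a \emph{Bernstein algebra}.
\end{definition}

In particular, $D_R$ is simple for every Bernstein algebra $R$.

\begin{lemma}\label{crit}
Let $R$ be a graded domain.
\begin{enumerate}
\item[(i)] If $D_R$ is simple, then $R$ is $D$-simple and the center of $D_R$ is $k$.
\item[(ii)] If there is $C$ such that $1\in\cB^{Cn}r\,\cB^{Cn}$ for all $n$ and all nonzero $r\in R_{\le n}$, then $R$ is a Bernstein algebra.
\end{enumerate}
\end{lemma}

\begin{proof}
If $1=\sum\alpha_ir\beta_i$, then the operator $\sum\alpha_i\circ\beta_i(1)$ sends $r$ to $1$. The center of $D_R$ lies in $R$, and it is a field when $D_R$ is simple. This proves (i).

Let $0\ne\delta\in\cB^n$. Some iterated commutator of $\delta$ with the $z_i$ is a nonzero element of $R_{\le n}$, and it lies in $\cB^{an}\delta\,\cB^{an}$. Hence the hypothesis of (ii) gives linear simplicity. By the first sentence of the proof, it also shows that each nonzero element of $R_{\le n}$ is sent to $1$ by an operator of order at most $Cn$. Thus $R$ has positive differential signature. These two properties make $R$ a Bernstein algebra by \cite[Theorem~4.32]{AHJNTW}.
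\end{proof}

\begin{remark}\label{field}
The formation of $D_R$ commutes with field extensions. A graded ring is $D$-simple exactly when, for every $n$, the operators of degree $-n$ have no common kernel on $R_n$. This condition is unaffected by field extensions. So is the simplicity of $D_R$, by Lemma~\ref{crit}(i). A $D$-simple ring has only one associated prime \cite[Lemma~4.7]{AHJNTW}, so in characteristic zero a $D$-simple graded domain is geometrically integral. By descending to finitely generated subfields, we may therefore prove our results in characteristic zero for $k=\CC$ only.
\end{remark}

\subsection{The algebra of symbols}

\begin{setup}\label{setup}
Let $R$ be a normal graded domain over an algebraically closed field $k$. Put $X=\Spec R$, and let $U$ be its smooth locus. Put $x_i=z_i$ for $i\le d$. Let $f\ne0$ be a homogeneous multiple of $x_1\cdots x_d$ such that the $x_i$ are \'etale coordinates on $X_f$ and the derivations $f\partial_i$ preserve $R$, where $\partial_i=\partial/\partial x_i$. In characteristic zero, such an $f$ exists after renumbering the $z_i$. Set $W=T^*U$ and
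\[
S=\cO(W)=\bigoplus_{j\ge0}H^0(U,\Sym^jT_U)\subseteq R_f[\xi_1,\dots,\xi_d],
\]
where $\xi_i$ is the symbol of $\partial_i$. Note that $f\xi_i\in S$. The algebra $S$ is graded by degree and by the order $j$, and hence by weight. We write $S_{\le n}$ for the sum of the components of weight at most $n$. The variety $W$ carries the forms
\[
\theta=\sum\xi_i\,dx_i,\qquad \omega=d\theta,\qquad \Omega=d\xi_1\wedge dx_1\wedge\dots\wedge d\xi_d\wedge dx_d .
\]
The form $\Omega$ vanishes nowhere on $W$ and has weight $ad$. We put $m_0=2d\deg f+a$.
\end{setup}

Suppose that $k=\CC$. There is a finitely generated subring $\Lambda\subseteq\CC$ over which these data are defined, and such that every homomorphism $\Lambda\to\overline{\FF}_p$ yields data as in Setup~\ref{setup}. We call such a homomorphism a \emph{reduction}, and mark the resulting objects with a bar. We enlarge $\Lambda$ when needed. The symbol algebra $\bar S$ of $\bar R$ may contain elements that do not come from $S$, but we can control this in bounded weight.

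\begin{lemma}\label{lift}
For each $m\ge2$ there are a nonzero $\Delta_m\in\Lambda$ and finitely many $\sigma_i\in S_{\le m}$, defined over $\Lambda$, with the following property. In every reduction with $\bar\Delta_m\ne0$, the space $\bar S_{\le m}$ lies in the span of the $\bar\sigma_i$.

Moreover, $\Delta_m$ is a determinant of size $m^{O(1)}$. Each of its entries is a coefficient of some $h_l$, multiplied by an integer of absolute value $O(m)$.
\end{lemma}

\begin{proof}
The inclusion $T_U\subseteq\cO_U^N$ embeds $S$ in $R[\zeta_1,\dots,\zeta_N]$, where $\zeta_i$ has weight $a-\deg z_i\ge1$. The embedding in $R_f[\xi]$ is recovered by setting $\zeta=(\xi,0)$. In every characteristic, a polynomial $\sigma\in k[z,\zeta]$ that represents an element of $S$ satisfies
\[
\sum_i\frac{\partial h_l}{\partial z_i}\frac{\partial\sigma}{\partial\zeta_i}=\sum_{l'}\tau_{ll'}h_{l'}\qquad(1\le l\le b)
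\]
for some $\tau_{ll'}\in k[z,\zeta]$. In characteristic zero these equations characterize $S$, since they express invariance under translation by conormal vectors. For $\sigma$ of weight at most $m$, and $\tau_{ll'}$ of weight at most $m+C$, they form a linear system of size $m^{O(1)}$. Let $\Delta_m$ be a nonzero minor of maximal size, and let the $\sigma_i$ come from the basis of solutions given by Cramer's rule.
\end{proof}

\section{Crystalline differential operators}

Throughout this section we work in Setup~\ref{setup} with $k$ of characteristic $p>0$. Our aim is to show that operators of negative degree force symbols to have poles.

\subsection{Reduced traces}

Let $\cD$ be the sheaf of crystalline differential operators on $U$, that is, the enveloping algebra of the Lie algebroid $T_U$. Its sections of order less than $p$ are the usual differential operators of that order. By \cite[Sections~1.3 and~2.2]{BMR}, there is a ring isomorphism $\iota$ from $\Sym T_U$ onto the center of $\cD$. In \'etale coordinates it is given by $\iota(r)=r^p$ and $\iota(\xi_i)=\partial_i^p$. Moreover, $\cD$ is an Azumaya algebra of degree $p^d$ over its center, and its restriction to the zero section is $\End_{\cO_U^p}(\cO_U)$.

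Put $A=H^0(U,\cD)$. This ring acts on $R$, and $A_f=\cD(X_f)$. Let $A^n$ be the span of its homogeneous elements of weight at most $n$.

\begin{lemma}\label{trace}
There are finitely many $b_i^*\in A_f$ and a constant $n_0$ such that, for all $n$,
\[
A^n\subseteq\sum_i\iota(S_{\le n/p+n_0})\,b_i^*.
\]
\end{lemma}

\begin{proof}
The reduced trace followed by $\iota^{-1}$ gives a map $\tr\colon A\to S$. The monomials $x^\mu\partial^\nu$ with all exponents less than $p$ form a basis of $A_f$ over its center. If some exponent is less than $p-1$, the monomial is a commutator and has trace zero. The remaining monomial has degree zero and trace $(-1)^d$. Indeed, $x_i^{p-1}\partial_i^{p-1}=(x_i\partial_i+1)^{p-1}-1$, and the conjugates of $x_i\partial_i$ are its translates by $\FF_p$. Since $\iota$ multiplies degree and order by $p$, expansion in this basis gives $\tr(A^n)\subseteq S_{\le n/p}$.

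The elements $x^\mu(f^p\partial)^\nu$ lie in $A$ and form another basis $\{b_i\}$. If $\{b_i^*\}$ is its dual for the trace form, then $\alpha=\sum_i\iota(\tr(\alpha b_i))\,b_i^*$ for every $\alpha\in A$.
\end{proof}

\subsection{Poles of symbols}

Our valuations are trivial on $k$. In the next lemma they may take the value $\infty$ on nonzero elements. The lemma is a Frobenius analogue of a uniform estimate for asymptotic multiplier ideals \cite[Theorem~11.2.21]{Laz}.

\begin{lemma}\label{transfer}
Let $v$ be a real valuation on $R_f[\xi]$ that is nonnegative on $R$. Let $m\ge m_0$ and $\rho\ge v(f)$. If $v\ge-\rho$ on $S_{\le m}$, then $v\ge-8d\rho n/m$ on $S_{\le n}$ for every $n>0$.
\end{lemma}

\begin{proof}
Let $g\in S_{\le n}$, let $q$ be a large power of $p$, and put $l=\lfloor qm/2n\rfloor$. With $y=(x,\xi)$, write
\[
g^l=\sum_{0\le\mu_i<q}g_\mu^q\,y^\mu,\qquad g_\mu\in R_f[\xi].
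\]
Each $g_\mu$ has weight at most $m/2$. The trace of the $q$-th power Frobenius on top forms, together with the trivialization $\Omega$, defines a map $\Phi\colon\cO_W\to\cO_W$. In coordinates,
\[
f^dg_\mu=\Phi\Big(g^lf^{dq}\prod_iy_i^{q-1-\mu_i}\Big).
\]
The argument of $\Phi$ lies in $S$, so $f^dg_\mu\in S_{\le m}$. Thus $v(g_\mu)\ge-(d+1)\rho$. Also $v(x_i)\ge0$, and $v(\xi_i)\ge-2\rho$ because $f\xi_i\in S_{\le m}$. Hence $l\,v(g)\ge-4dq\rho$, and we let $q\to\infty$.
\end{proof}

\begin{definition}\label{gauss}
In any characteristic, a \emph{divisorial valuation} is a positive rational multiple of the order of vanishing along a prime divisor $P$ on a smooth birational model. Let $v$ be such a valuation of $K$. Choose \'etale coordinates $t_1,\dots,t_d$ at the generic point of $P$, with $P=\{t_1=0\}$. Let $\eta_i$ be the symbol of $\vartheta_i=t_i\,\partial/\partial t_i$. We extend $v$ to $K[\xi]=K[\eta]$ by
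\[
\hat v\Big(\sum c_\mu\eta^\mu\Big)=\min_\mu v(c_\mu).
\]
\end{definition}

\begin{lemma}\label{gausslem}
Suppose that $\delta(f)=1$ for some $\delta\in A^n$, and let $m>\max\{m_0,8dn\}$. Let $v$ be a divisorial valuation of $K$ that is nonnegative on $R$, with $v(f)>0$. Then $\hat v(g)<-v(f)$ for some $g\in S_{\le m}$.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{transfer} gives $\hat v\ge-\varepsilon j$ on $S_{\le j}$ for all $j$, where $\varepsilon=8d\,v(f)/m$. Define $\hat v$ on crystalline operators over $K$ by $\hat v(\sum c_\mu\vartheta^\mu)=\min v(c_\mu)$. Since $v(\vartheta_ic)\ge v(c)$ for $c\in K$, this defines a ring filtration. The associated graded ring is a domain, because its own associated graded ring for the order is $(\gr_vK)[\eta]$. Hence $\hat v(\delta^l)=l\hat v(\delta)$.

As $\iota(\eta_i)=\vartheta_i^p-\vartheta_i$, we have $\hat v(\iota(g))\ge p\,\hat v(g)$. Lemma~\ref{trace} now gives $\hat v(\delta^l)\ge-\varepsilon nl-C$ for all $l$, so $\hat v(\delta)\ge-\varepsilon n$. Then $0=v(\delta(f))\ge v(f)-\varepsilon n>0$, which is absurd.
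\end{proof}

\subsection{Ramification along an arc}

The following estimate is the main technical result of the paper.

\begin{proposition}\label{ram}
Let $\gamma\colon R_f[\xi]\to k((t))$ be a $k$-algebra map with $\gamma^*\theta=dt/t$. Let $\varepsilon\ge0$ be such that $\ord_t\gamma(g)\ge-\varepsilon n$ for all $n$ and all $g\in S_{\le n}$. Let $r_1,\dots,r_\ell\in R$ and $\delta_1,\dots,\delta_\ell\in A^p$ be homogeneous, with $\deg r_i=-\deg\delta_i<p$. Suppose that the constant term of $\delta_i(r_j)$ is $1$ for $i=j$ and $0$ otherwise. Then
\[
\ell^2\le\big(3(a+2)\varepsilon+1/p\big)\,p^{2d}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a ramified algebra.}
Let $\lambda$ be an indeterminate, and let $L=k(\lambda)((t))$ with the valuation $\ord_t$. Define $\gamma_\lambda\colon R_f[\xi]\to k((t))[\lambda]\subseteq L$ to agree with $\gamma$ on $R_f$ and to send $\xi_i$ to $\lambda\gamma(\xi_i)$. Since $S_{\le n}$ is graded by order, we still have $\ord_t\gamma_\lambda\ge-\varepsilon n$ on $S_{\le n}$. Let $Q$ be the central simple $L$-algebra obtained from $A_f$ by base change along $\gamma_\lambda\iota^{-1}$.

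Write $[b,c)$ for the cyclic algebra with relations $y^p-y=b$, $x^p=c$, and $yx=x(y+1)$. The generators $x_i$ and $x_i\partial_i$ exhibit $Q$ as the tensor product of the algebras $[\lambda\gamma(x_i\xi_i),\gamma(x_i))$. There is a homomorphism from the group of absolute differentials $\Omega^1_L$ to the Brauer group of $L$ that sends $b\,dc/c$ to $[b,c)$ \cite[Section~9.2]{GS}. Since $t$ is a $p$-basis of $k((t))$, we have
\[
\sum_i\lambda\gamma(\xi_i)\,d\gamma(x_i)=\lambda\,dt/t\quad\text{in }\Omega^1_L.
\]
Thus $Q$ is Brauer equivalent to $\DD=[\lambda,t)$. The equation $y^p-y=\lambda$ defines an unramified extension of $L$ of degree $p$, from which $t$ is not a norm. So $\DD$ is a division algebra, with value group $\frac1p\mathbb Z$ and with residue field of degree $p$ over $k(\lambda)$. We identify $Q$ with $\End_\DD(V)$, where $V$ is a right $\DD$-vector space of dimension $p^{d-1}$.

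\emph{Step 2: an almost invariant valuation.}
We use the extremal norm construction of Rota and Strang \cite{RS}. For $u\in V$, let $\nu_0(u)$ be the least valuation of a coordinate of $u$ in a fixed basis. By Lemma~\ref{trace}, we have $\nu_0(\alpha u)\ge\nu_0(u)-\varepsilon n/p-C$ for all $n$ and all $\alpha\in A^n$. Therefore
\[
\nu(u)=\inf\{\nu_0(\alpha u)+\varepsilon n/p \mid n\ge0,\ \alpha\in A^n\}
\]
is a valuation on the $\DD$-vector space $V$, with $\nu_0-C\le\nu\le\nu_0$. For $\alpha\in Q$ put $\nu(\alpha)=\inf_{u\ne0}(\nu(\alpha u)-\nu(u))$. Then $\nu(\alpha\beta)\ge\nu(\alpha)+\nu(\beta)$, and
\begin{equation}\label{almost}
\nu(\alpha)\ge-\varepsilon n/p\quad\text{for }\alpha\in A^n.
\end{equation}

The lattices $\{\nu\ge s\}$ with $0\le s\le1/p$ induce a flag in $\{\nu\ge0\}/\{\nu\ge1/p\}$. Lifting a basis adapted to this flag gives a basis $\{u_i\}$ of $V$ such that $\nu(\sum u_ic_i)=\min(\nu(u_i)+\ord_tc_i)$. In this basis,
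\[
\nu(\alpha)=\min_{i,j}\big(\ord_t\alpha_{ij}+\nu(u_i)-\nu(u_j)\big).
\]
Put $\tau=(a+2)\varepsilon$. There are $p^{2d-2}$ matrix entries. An interval of length $3\tau$ contains at most $3\tau p+1$ values of $\DD$, and each value contributes dimension $p$ over $k(\lambda)$. Hence
\begin{equation}\label{count}
\dim_{k(\lambda)}\frac{\{\alpha\in Q\mid\nu(\alpha)\ge-\tau\}}{\{\alpha\in Q\mid\nu(\alpha)>2\tau\}}\le(3\tau p+1)\,p^{2d-1}.
\end{equation}

\emph{Step 3: specialization to the zero section.}
Suppose that $\ell^2$ exceeds this bound. Let $E$ be the Euler derivation, and put $e=1-E^{p-1}\in A^{ap}$. By \eqref{almost}, the elements $r_ie\delta_j$, $e\delta_i$, and $r_je$ all have $\nu\ge-\tau$. By \eqref{count}, there is a nontrivial combination
\[
\beta=\sum_{i,j}c_{ij}(\lambda)\,r_ie\delta_j\quad\text{with}\quad\nu(\beta)>2\tau .
\]
After scaling by an element of $k(\lambda)$, we may assume that all $c_{ij}$ lie in $k[\lambda]$ and that $c_{i_0j_0}(0)\ne0$ for some $i_0,j_0$. The element $\psi=e\delta_{i_0}\beta r_{j_0}e$ has $\nu(\psi)>0$, so its powers tend to zero. Thus the nonleading coefficients of its reduced characteristic polynomial have positive valuation. Since $\psi$ is defined over $k((t))[\lambda]$, these coefficients lie in $t\,k[[t]][\lambda]$.

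Now set $\lambda=0$. The resulting polynomial is obtained by applying $\gamma\iota^{-1}$ to the characteristic polynomial $\chi$, over $R_f^p$, of the operator
\[
\psi_0=\sum_{i,j}c_{ij}(0)^p\,e\delta_{i_0}r_ie\delta_jr_{j_0}e
\]
acting on $R_f$. On $R$, the operator $e$ is the projection onto the degrees divisible by $p$. As $0\le\deg r_i<p$, each $e\delta_ir_je$ acts on $R$ either as zero or with degree zero. Hence $\psi_0$ is an $R^p$-linear endomorphism of $R$ of degree zero. Such endomorphisms form a finite-dimensional $k$-algebra, so $\chi$ has coefficients in $k$. Finally, $\psi_0(1)=c_{i_0j_0}(0)^p\ne0$, so $\chi$ has a nonzero root. Some nonleading coefficient of $\chi$ is therefore a nonzero constant, and its image does not lie in $t\,k[[t]]$. This is a contradiction.
\end{proof}

\section{Finite generation in characteristic zero}

We now prove Theorem~\ref{A}. Until Corollary~\ref{corA}, we work in Setup~\ref{setup} with $k=\CC$, and we assume that $R$ is $D$-simple.

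\subsection{Regularity of the Liouville form}

\begin{lemma}\label{lower}
There are finitely many homogeneous operators $\alpha_1,\dots,\alpha_c\in D_R$ of negative degree such that every nonzero $r\in R_n$ is sent to a nonzero constant by some word of length at most $n$ in the $\alpha_i$.
\end{lemma}

\begin{proof}
The homogeneous elements of $D_R$ of negative degree generate a left ideal of the Noetherian ring $D_K$. Choose generators $\alpha_i$ of this ideal among them. If $r\ne0$ is homogeneous of positive degree, then some operator of negative degree sends $r$ to $1$. So $\alpha_i(r)\ne0$ for some $i$, and we conclude by induction on the degree.
\end{proof}

\begin{theorem}\label{liouville}
Let $P$ be a prime divisor on a smooth birational model of $W$. If $\ord_P$ is nonnegative on $S$, then $\theta$ has no pole along $P$.
\end{theorem}

\begin{proof}
\emph{Step 1: an arc.}
Suppose that $\theta$ has a pole along $P$. Shrink the model so that the complement of $P$ is open in $T^*X_f$. Then every element of $S$ is regular on the model. Take a smooth curve through a general point of $P$ with general tangent direction, and expand in a local parameter $t$. This gives $\gamma\colon R_f[\xi]\to\CC((t))$ with $\gamma(S)\subseteq\CC[[t]]$ and $\gamma^*\theta=u\,dt/t$, where $\ord_tu\le0$. Replace each $\gamma(\xi_i)$ by $u^{-1}\gamma(\xi_i)$. As $S$ is graded by order, we now have
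\[
\gamma(S)\subseteq\CC[[t]]\quad\text{and}\quad\gamma^*\theta=dt/t .
\]
The series $\gamma(z_i)$, $\gamma(\xi_i)$, and $\gamma(f)^{-1}$ are algebraic, so their coefficients lie in a finitely generated ring by Eisenstein's theorem. Lift the operators $\alpha_i$ of Lemma~\ref{lower} to homogeneous operators on $\CC[z]$. Enlarge $\Lambda$ so that $\gamma$ and these lifts are defined over it, and fix generators of the ring $\Lambda$.

\emph{Step 2: two determinants.}
Let $n$ be large; all implied constants below are independent of $n$. Put
\[
\ell=\dim R_{\le n}\asymp n^d\qquad\text{and}\qquad m=\lceil(\log n)^{5d}\rceil .
\]
Say that an element of $\Lambda$ has \emph{size at most $T$} if it is an integer polynomial of degree at most $T$ in the generators, and the absolute values of the coefficients sum to at most $n^T$. The element $\Delta_m$ of Lemma~\ref{lift} has size $(\log n)^{O(1)}$.

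Consider the matrix whose rows are indexed by the words $\alpha$ of length at most $n$ in the $\alpha_i$, and whose columns are indexed by the monomials $z^\mu$ of degree at most $n$. Its entries are the constant terms of the $\alpha(z^\mu)$. By Lemma~\ref{lower} it has rank $\ell$. Each $\alpha_i$ sends a monomial of degree at most $n$ to a combination of boundedly many monomials, with coefficients of size $O(1)$. So the entries have size $O(n)$, and there is a nonzero $\ell\times\ell$ minor $\Theta$ of size $O(n\ell)$.

\emph{Step 3: a good reduction.}
Choose a Noether normalization $\QQ[u_1,\dots,u_s]\subseteq\Lambda\otimes\QQ$. The norm of $\Theta\Delta_m$ is a nonzero polynomial in the $u_i$ of degree $n^{O(1)}$. Hence it does not vanish at some integer point with coordinates $n^{O(1)}$. A maximal ideal above this point gives a map $\varphi$ from $\Lambda$ to a number field of bounded degree, with $\varphi(\Theta\Delta_m)\ne0$.

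The generators of $\Lambda$ satisfy fixed monic equations over $\QQ[u_1,\dots,u_s]$, so their images have logarithmic height $O(\log n)$. If $y\in\Lambda$ has size at most $T$, then $\varphi(y)$ has height $O(T\log n)$. When $\varphi(y)\ne0$, it follows that
\[
\sum_{\mathfrak p}|\ord_{\mathfrak p}\varphi(y)|=O(T),
\]
where $\mathfrak p$ runs over the primes of residue characteristic greater than $n$. Consequently, all but $O(n)$ of these primes have the following properties:
\[
\varphi(\Lambda)\text{ is $\mathfrak p$-integral},\qquad\ord_{\mathfrak p}\varphi(\Delta_m)=0,\qquad\ord_{\mathfrak p}\varphi(\Theta)\le\ell/2 .
\]
Let $c_0\ge1$ bound the weights of the $\alpha_i$. The number of rational primes $p$ with $c_0n<p\le n(\log n)^2$ is of order $n\log n$. So for large $n$, some $\mathfrak p$ with the three properties lies over such a $p$. It defines a reduction $\Lambda\to\overline\FF_p$.

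\emph{Step 4: the contradiction.}
In this reduction, Lemma~\ref{lift} shows that $\ord_t\bar\gamma\ge0$ on $\bar S_{\le m}$. Since $\gamma(f)$ is a unit of $\Lambda((t))$, its order does not change under reduction. By Lemma~\ref{transfer}, the first hypothesis of Proposition~\ref{ram} holds with $\varepsilon=O(1/m)$.

The $\bar\alpha_i$ have order less than $p$, so they are crystalline operators, and the words of length at most $n$ in them lie in $A^p$. As $\ord_{\mathfrak p}\varphi(\Theta)\le\ell/2$, the reduction of our matrix has rank at least $\ell/2$. The matrix is block diagonal with respect to degree. It therefore provides at least $\ell/2$ pairs $r_i,\delta_i$ as in Proposition~\ref{ram}. That proposition gives
\[
\ell^2=O(p^{2d}/m)=O\big(n^{2d}(\log n)^{-d}\big),
\]
which is false for large $n$.
\end{proof}

\subsection{Log discrepancies and finite generation of symbols}

For a divisorial valuation $w=c\cdot\ord_P$ of $\CC(W)$, put $\ld(w)=c\,(1+\ord_P\Omega)$. Fix $\delta\in\cB^n$ with $\delta(f)=1$, and an integer $m_1>\max\{m_0,8dn\}$.

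\begin{lemma}\label{char0}
\begin{enumerate}
\item[(i)] Let $m\ge m_0$. If a divisorial valuation $w$ of $\CC(W)$ is nonnegative on $S_{\le m}$, then $w\ge-8d\,w(f)j/m$ on $S_{\le j}$ for every $j$.
\item[(ii)] If a divisorial valuation $v$ of $K$ is nonnegative on $R$ and $v(f)>0$, then $\hat v(g)<-v(f)$ for some $g\in S_{\le m_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that one of the statements fails for some valuation. Enlarge $\Lambda$ so that $\Delta_m$, respectively $\Delta_{m_1}$, is a unit. Spread out the divisor, its coordinates, the operator $\delta$, and in case (i) an element of $S_{\le j}$ that violates the bound. In a general reduction, any prescribed finite set of rational functions keeps its orders along the divisor. We apply this to $f$, the $z_i$, the violating element, and the $\sigma_i$ of Lemma~\ref{lift}; in case (ii) we use the coefficients of the $\sigma_i$ as polynomials in $\eta$. The reduction then contradicts Lemma~\ref{transfer}, respectively Lemma~\ref{gausslem}.
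\end{proof}

\begin{proposition}\label{margin}
If a divisorial valuation $w$ of $\CC(W)$ is nonnegative on $S$ and $w(f)>0$, then $\ld(w)\ge w(f)/m_1$.
\end{proposition}

\begin{proof}
We may assume that $w=\ord_P$. By Theorem~\ref{liouville}, the form $\omega$ is regular along $P$. Its Pfaffian vanishes to order $\ld(w)-1\ge0$, so the Poisson bivector $\omega^{-1}$ has a pole of order at most $\ld(w)-1$. A form $d\log g\wedge d\log g'$ has at most a simple pole. Therefore
\[
w(\{g,g'\})\ge w(g)+w(g')-\ld(w)\quad\text{for all }g,g'\in\CC(W).
\]
The restriction $v$ of $w$ to $K$ is nontrivial, and hence divisorial. In the notation of Definition~\ref{gauss}, we have $\partial g/\partial\eta_i=\pm\,t_i^{-1}\{g,t_i\}$. Thus $\partial/\partial\eta_i$ lowers $w$ by at most $\ld(w)$.

Take $g=\sum c_\mu\eta^\mu$ as in Lemma~\ref{char0}(ii). We may assume that $g$ is homogeneous in $\eta$, say of order $j\le m_1$. Differentiating $j$ times gives $v(c_\mu)\ge w(g)-j\ld(w)\ge-m_1\ld(w)$ for all $\mu$. Hence $-v(f)>-m_1\ld(w)$.
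\end{proof}

A normal variety has \emph{symplectic singularities} if its smooth locus carries a symplectic form that extends regularly to a resolution. Such singularities are rational and Gorenstein \cite{Bea}.

\begin{theorem}\label{fg}
The algebra $S$ is finitely generated. The variety $Y=\Spec S$ has terminal symplectic singularities, and it contains $W$ as an open subset whose complement has codimension at least two. The singular locus of $Y$ has codimension at least four.
\end{theorem}

\begin{proof}
We may assume that $X$ is singular, so $d\ge2$. Let $\mathfrak a\subseteq R$ be the radical ideal of the singular locus; it contains $f$. Let $Y_0$ be the normalization of $\Spec\CC[S_{\le m}]$, where $m>8ad^2m_1$. For $g\in\mathfrak a$, the algebra $S_g=\cO(T^*X_g)$ is finitely generated. So for large $m$ we have $W=Y_0\smallsetminus V(\mathfrak a)$. Let $V\to Y_0$ be a projective resolution that is an isomorphism over $W$ and is equivariant for the $\Gm$-action given by weight.

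\emph{Step 1: $\Omega$ is regular on $V$.}
Let $w$ be the order of vanishing along a divisorial component of $V\smallsetminus W$. Then $w$ is $\Gm$-invariant, it is nonnegative on $S_{\le m}$, and $w(f)>0$. Put $s=8d\,w(f)/m$, and define
\[
w_s\Big(\sum_jg_j\Big)=\min_j\big(w(g_j)+sj\big),\qquad g_j\text{ of weight }j.
\]
Write $\CC(W)=K_0(y)$, where $K_0$ is the subfield of weight zero and $y$ is homogeneous of weight $c>0$. Both $w$ and $w_s$ are monomial extensions, with respect to $y$, of one divisorial or trivial valuation of $K_0$. In particular, $w_s$ is divisorial. Since $\Omega=y^{ad/c}\,\Omega_0\wedge dy/y$ for a top form $\Omega_0$ of $K_0$, we have $\ld(w_s)=\ld(w)+ads$.

By Lemma~\ref{char0}(i), the valuation $w_s$ is nonnegative on $S$. As $w_s(f)\ge w(f)$, Proposition~\ref{margin} gives
\[
\ld(w)\ge w(f)\Big(\frac1{m_1}-\frac{8ad^2}m\Big)>0 .
\]

\emph{Step 2: finite generation.}
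By \cite[Theorem~1.2]{BCHM}, the variety $V$ has a canonical model $V^c$ over $Y_0$. It has canonical singularities and contains $W$. The divisor of $\Omega$ on $V^c$ is effective by Step~1, and it is ample over the affine variety $Y_0$. Hence the complement $Y_1$ of its support is affine, and $W\subseteq Y_1$.

Let $\Gamma$ be the divisorial part of $Y_1\smallsetminus W$. On a klt variety, the algebra $\bigoplus_{j\ge0}\cO(j\Gamma)$ is finitely generated for every Weil divisor $\Gamma$; this is a consequence of \cite{BCHM}, see \cite[Theorem~92]{Kol}. Thus $S=\bigcup_jH^0(Y_1,\cO(j\Gamma))$ is finitely generated.

The variety $Y$ is normal and affine, and $W=Y\smallsetminus V(\mathfrak a)$. Since $\cO(W)=\cO(Y)$, the complement of $W$ has codimension at least two. So $\omega$ extends to a symplectic form on the smooth locus of $Y$. It is regular on every resolution by Theorem~\ref{liouville}.

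\emph{Step 3: the singular locus.}
The components of the singular locus of $Y$ have even codimension \cite[Theorem~2.3]{Kal}. Suppose that one of them, $\Sigma$, has codimension two. At a general point of $\Sigma$, the variety $Y$ is analytically the product of a Du Val singularity and a smooth germ. It is thus the quotient of a smooth germ by a finite group that acts freely outside its fixed locus $\Sigma'$. The form $\omega$ pulls back to an invariant symplectic form, so $\Sigma'$ is a symplectic submanifold of codimension two.

On the other hand, $\Sigma$ is a component of $V(\mathfrak a)\subseteq Y$. Near a general point of $\Sigma$, it is therefore the zero set of two general linear combinations $f_1,f_2$ of generators of $\mathfrak a$. They define a flat map from the smooth germ to $\CC^2$. As $f_1,f_2\in R$, we have $\{f_1,f_2\}=0$, that is, $df_1\wedge df_2\wedge\omega^{d-1}=0$. So $\omega^{d-1}$ vanishes on the smooth fibers of this map. Their integration currents converge to a positive multiple of that of $\Sigma'$. Hence $\omega^{d-1}$ vanishes on $\Sigma'$, a contradiction.

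The singular locus therefore has codimension at least four. For symplectic singularities this is equivalent to being terminal \cite{Nam1}.
\end{proof}

\subsection{Lifting symbols to operators}

The next proof is an obstruction argument of a kind that is familiar in deformation quantization; compare \cite{BKa}.

\begin{theorem}\label{quant}
The symbol map $\gr D_R\to S$ is an isomorphism.
\end{theorem}

\begin{proof}
Let $\cD^j$ be the sheaf of operators of order at most $j$ on $U$, and put $S^j=H^0(U,\Sym^jT_U)$. Since $R$ is normal, $D_R=\bigcup_jH^0(U,\cD^j)$. It suffices to prove the following statement for all $r\ge1$:
\begin{center}
$(*_r)$\quad for every $j$, each element of $S^j$ lifts to $H^0(U,\cD^j/\cD^{j-r})$.
\end{center}
This is clear for $r=1$. Assume $(*_r)$, and let $g\in S^j$. On an affine cover of $U$, choose operators $g_i$ with symbol $g$ whose differences lie in $\cD^{j-r}$. The symbols of the differences define a class
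\[
o(g)\in H^1(U,\Sym^{j-r}T_U)\subseteq H^1(W,\cO_W).
\]
Two lifts of $g$ differ by a section of $\cD^{j-1}/\cD^{j-r}$. Applying $(*_r)$ repeatedly to leading symbols shows that every such section lifts to $\cD^{j-1}/\cD^{j-r-1}$. Hence $o(g)$ depends only on $g$. Taking products and commutators of local lifts gives
\begin{equation}\label{cocycle}
o(gg')=g\,o(g')+g'o(g),\qquad o(\{g,g'\})=H_g\,o(g')-H_{g'}\,o(g),
\end{equation}
where $H_g=\{g,-\}$. To obtain $(*_{r+1})$ we must show that $o=0$.

Let $M$ be the smooth locus of $Y$, and put $Z=M\smallsetminus W$. Since $Y$ is affine and Cohen--Macaulay, with singular locus of codimension at least four, we have $H^1(M,\cO_M)=H^2(M,\cO_M)=0$.

Suppose that $r=1$. Choose local volume forms on $U$, with transition functions $u_{ii'}$. Choose each $g_i$ equal to $(-1)^j$ times its formal adjoint for the corresponding volume form. A change of volume form conjugates the adjoint by $u_{ii'}$, so $o(g)$ is represented by $\pm\frac12H_g(u_{ii'})/u_{ii'}$. Up to a scalar, this is the contraction of $H_g$ with the Atiyah class of a line bundle on $W$. The line bundle and the vector field both extend to the smooth variety $M$. Thus $o(g)$ comes from $H^1(M,\cO_M)=0$.

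Suppose that $r\ge2$. Let $\mathcal N=\mathcal H^2_Z(\cO_M)$, which is a $D$-module on $M$. The lower local cohomology sheaves vanish, so
\[
H^1(W,\cO_W)\cong H^2_Z(M,\cO_M)=\Gamma(M,\mathcal N).
\]
The map $dg\mapsto H_g$ identifies $\Omega^1_M$ with $T_M$. By the first identity in \eqref{cocycle}, there is $\beta\in\Gamma(M,\Omega_M^1\otimes\mathcal N)=H^2_Z(M,\Omega^1_M)$ with $\beta(H_g)=o(g)$ for all $g$. By the second identity, $\beta$ is closed. Consider the spectral sequence
\[
E_1^{i,j}=H^j_Z(M,\Omega^i_M)\Longrightarrow H^{i+j}(M,W;\CC).
\]
Its terms with $j<2$ vanish, so $E_2^{1,2}=E_\infty^{1,2}$. Also $H^3(M,W;\CC)=0$, because $Z$ has real codimension at least four. Hence $\beta$ is exact: there is $\kappa\in H^1(W,\cO_W)$ with $o(g)=H_g\kappa$ for all $g$. Now $o$ lowers the order by $r$, and the bracket lowers it by one. So we may replace $\kappa$ by its component of order $1-r<0$. This component is zero, since $H^1(W,\cO_W)=\bigoplus_{j\ge0}H^1(U,\Sym^jT_U)$.
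\end{proof}

\begin{corollary}\label{corA}
Let $R$ be a $D$-simple normal graded domain over an algebraically closed field of characteristic zero. Then $D_R$ is finitely generated and is left and right Noetherian. Moreover, $R$ has rational singularities and is of klt type.
\end{corollary}

\begin{proof}
By Remark~\ref{field} we may take $k=\CC$. The first statement holds because $\gr D_R=S$ is commutative and finitely generated. The ring $R$ is the ring of invariants of $S$ for the $\Gm$-action given by order. Reductive quotients preserve rational singularities \cite{Bou} and the property of being of klt type \cite{BGLM}.
\end{proof}

Neither $D$-simplicity nor normality can be dropped from Theorem~\ref{A}.

\begin{example}
The ring $\CC[x,y,z]/(x^3+y^3+z^3)$ is normal but not $D$-simple. Its ring of differential operators is neither finitely generated nor Noetherian \cite{BGG}.
\end{example}

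\begin{example}
Let $R=\CC\oplus(x,y)^2\subseteq\CC[x,y]$, and let $E$ be the Euler derivation. The operators $(1-E)\partial_x^i\partial_y^j$ map $\CC[x,y]$ into $R$, and they show that $R$ is $D$-simple. This ring is not normal, and it is not Cohen--Macaulay.
\end{example}

\section{Bernstein algebras in characteristic zero}

Theorem~\ref{A} places $D_R$ within the scope of the following result. Here the dimension of a finitely generated module is the dimension of its associated variety.

\begin{theorem}[{\cite[Theorem~1.1(1)]{Los}}]\label{losev}
Let $\cE$ be an $\mathbb N$-filtered $\CC$-algebra with $[\cE^i,\cE^j]\subseteq\cE^{i+j-a}$ and with $\gr\cE$ finitely generated. Suppose that $\Spec\gr\cE$ has finitely many symplectic leaves, each with finite algebraic fundamental group. Then every simple $\cE$-module $N$ satisfies $2\dim N\ge\dim(\cE/\operatorname{Ann}N)$.
\end{theorem}

As Losev notes, the hypothesis on the leaves holds for positively graded symplectic singularities, by \cite[Theorem~2.3]{Kal} and \cite{Nam2}. In the next theorem we do not assume that $R$ is normal.

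\begin{theorem}\label{B0}
Let $R$ be a graded domain over a field of characteristic zero. If $D_R$ is simple, then $R$ is a Bernstein algebra.
\end{theorem}

\begin{proof}
We verify the condition in Lemma~\ref{crit}(ii). For each $r$ it is a condition of linear algebra, so we may take $k=\CC$ by Remark~\ref{field}. Let $\wt R$ be the normalization of $R$, and let $\CC[y_1,\dots,y_d]\subseteq R$ be a graded Noether normalization. Choose a nonzero homogeneous $f$ such that $f\wt R\subseteq R$ and the derivations $f\partial/\partial y_i$ preserve $R$. Then
\[
fD_{\wt R}\subseteq D_R\qquad\text{and}\qquad D_Rf\subseteq D_{\wt R}.
\]
The second inclusion and Lemma~\ref{crit}(i) show that $\wt R$ is $D$-simple. Let $\wt\cB^\bullet$ be its Bernstein filtration, where we take one value of $a$ that works for both rings. By Theorem~\ref{A}, the associated graded ring of $\wt\cB^\bullet$ is the coordinate ring of a positively graded symplectic singularity $Y$ of dimension $2d$.

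\emph{Step 1: small bimodules.}
Let $\FF$ be an algebraic closure of $\CC(s)$; it is isomorphic to $\CC$ as a field. Put
\[
\cE=D_R\otimes D_R^{\mathrm{op}}\otimes\FF,\qquad\wt\cE=D_{\wt R}\otimes D_{\wt R}^{\mathrm{op}}\otimes\FF,\qquad g=f\otimes f.
\]
Both algebras lie in the domain $D_K\otimes D_K^{\mathrm{op}}\otimes\FF$, and $\cE$ is simple by Lemma~\ref{crit}(i). We have $g\wt\cE g\subseteq\cE$ and $g\cE g\subseteq\wt\cE$. If $0\ne u\in\wt\cE$, then $1\in\cE\,gug\,\cE$, and so $g^2\in\wt\cE u\wt\cE$. Thus $\wt\cE$ has a smallest nonzero ideal $J$. It contains $g^2$ and satisfies $J^2=J$.

Let $N$ be a finitely generated $\wt\cE$-module of dimension less than $2d$. Theorem~\ref{losev} applies to $\wt\cE$, since $\Spec\gr\wt\cE=(Y\times Y)_\FF$. So every simple subquotient of $N$ has nonzero annihilator, and is killed by $J$. The finitely generated module $JN=J(JN)$ then has no simple quotient. Hence $JN=0$, and in particular $g^2N=0$.

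\emph{Step 2: a two-sided functional equation.}
We make $(D_{R_f}\otimes\FF)f^s$ into an $\wt\cE$-module by left and right multiplication, using the rule
\[
f^s\beta=\sum_i\binom si\operatorname{ad}(f)^i(\beta)\,f^{-i}f^s .
\]
This rule is consistent because it holds for every integer value of $s$. It gives $\wt\cB^nf^s\wt\cB^n\subseteq(\wt\cB^{Cn}\otimes\FF)f^{-n}f^s$, a space of dimension $O(n^{2d})$. So the modules $N_j=\wt\cE f^{s+j}$, for $j\ge0$, have dimension at most $2d$.

The sum of the multiplicities along the $2d$-dimensional components of the associated variety is a nonnegative integer, and is additive on such modules. Therefore $N_j/N_{j+5}$ has dimension less than $2d$ for some $j$. By Step~1, we get $f^{s+j+4}\in N_{j+5}$. This linear relation descends to $\CC(s)$. Specializing $s$ to large integers, we find $l_0$ and $C$ such that
\[
f^l\in\wt\cB^Cf^{l+1}\wt\cB^C\quad\text{for all }l\ge l_0 .
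\]
By iteration, $f^{l_0+1}\in(f\wt\cB^{Cl})f^l(f\wt\cB^{Cl})$ for all $l\ge1$. Now $f\wt\cB^n\subseteq\cB^{n+\deg f}$, and $1\in D_Rf^{l_0+1}D_R$ by simplicity. Hence
\begin{equation}\label{powers}
1\in\cB^{Cl}f^l\,\cB^{Cl}\quad\text{for all }l\ge0 .
\end{equation}

\emph{Step 3: arbitrary elements.}
This reduction is in the spirit of \cite{JL}. Let $0\ne r\in R_{\le n}$. Its norm $P\in\CC[y]$ is a nonzero multiple of $r$ in $R$, of degree at most $Cn$. Write $\partial_i=\partial/\partial y_i$, and choose $\mu$ with $|\mu|\le Cn$ such that $\partial^\mu P$ is a nonzero constant. For $u\in\CC[y]$ we have the identity
\[
f^{j+2}\partial_i(u)=f\,[f\partial_i,f^ju]-j\,(f\partial_i)(f)\cdot f^ju
\]
in $D_R$. It shows that $f^{j+2}\partial_i(u)\in\cB^Cf^ju\,\cB^C$. Applying this $|\mu|$ times gives $f^{2|\mu|}\in\cB^{Cn}r\,\cB^{Cn}$. Together with \eqref{powers}, this completes the proof.
\end{proof}

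\section{Bernstein algebras in prime characteristic and FFRT}

In prime characteristic, Theorem~\ref{B} has a direct proof. The idea is to apply simplicity to a single operator that factors through the Frobenius map $F\colon R\to R$. Recall that $R$ has \emph{FFRT} if the $R$-modules $R^{1/p^e}$, taken together, have finitely many indecomposable graded summands up to isomorphism and degree shift \cite{SVdB}.

\begin{theorem}\label{Bp}
Let $R$ be a graded domain over a perfect field of characteristic $p>0$. If $D_R$ is simple, then $R$ has FFRT and is a Bernstein algebra.
\end{theorem}

\begin{proof}
Choose a nonzero homogeneous $R^p$-linear map $\pi\colon R\to R^p\subseteq R$. Write $\pi=F\phi$, so that $\phi(r^pr')=r\phi(r')$. Recall that $D_R=\bigcup_e\End_{R^{p^e}}(R)$. By simplicity,
\begin{equation}\label{pi}
1=\sum_j\alpha_j\pi\beta_j
\end{equation}
for some $e$ and some homogeneous $R^{p^{e+1}}$-linear operators $\alpha_j$ and $\beta_j$. We may assume that every term has degree zero.

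Since $\pi$ factors through $R^p$, this equation makes $R$ a graded $R^{p^{e+1}}$-summand of a finite sum of shifts of $R^p$. Equivalently, $R^{1/p^{e+1}}$ is an $R$-summand of a finite sum of shifts of $R^{1/p^e}$. Taking $p$-th roots repeatedly, we see that the same holds for every $R^{1/p^{e'}}$ with $e'>e$. The graded Krull--Schmidt theorem now gives FFRT.

For a real number $n\ge0$, let $\mu(n)$ be the least integer such that $1\in\cB^{\mu(n)}r\,\cB^{\mu(n)}$ for all nonzero $r\in R_{\le n}$. We claim that it is finite. By Lemma~\ref{crit}(i), the ring $D_R$ is a simple $D_R\otimes D_R^{\mathrm{op}}$-module with endomorphism ring $k$. By the Jacobson density theorem, each coordinate function on $R_{\le n}$ is induced by an element of $D_R\otimes D_R^{\mathrm{op}}$. This proves the claim. It remains to show that $\mu(n)=O(n)$.

For $\alpha\in D_R$, put $T(\alpha)=F\alpha\phi$. We have
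\[
\operatorname{ad}(z_i)^p\,T(\alpha)=[z_i^p,T(\alpha)]=T([z_i,\alpha]),
\]
so $T(\alpha)$ is a differential operator of order at most $p\ord\alpha+N(p-1)$. If $\alpha$ is homogeneous, then $T(\alpha)$ has degree $p\deg\alpha+\deg\pi$. Thus $T(\cB^n)\subseteq\cB^{pn+C}$.

Fix finitely many homogeneous generators of $R$ as an $R^p$-module, and let $0\ne r\in R_{\le n}$. Since $\phi(rR)\supseteq r\phi(R)\ne0$, there is a generator $c$ with $r'=\phi(cr)\ne0$. This element lies in $R_{\le n/p+C_0}$ for a constant $C_0\ge0$. As an operator, $r'$ equals $\phi\circ cr\circ F$. Hence an equation $1=\sum\alpha'_jr'\beta'_j$ gives
\[
\pi=\sum_jT(\alpha'_j)\,c\,r\,T(\beta'_j).
\]
Substituting this in \eqref{pi}, we obtain a constant $C_1\ge0$ with
\[
\mu(n)\le p\,\mu(n/p+C_0)+C_1 .
\]
For $n_i=p^i+2C_0$, it follows that $\mu(n_{i+1})+C_1\le p\,(\mu(n_i)+C_1)$. Since $\mu$ is nondecreasing, $\mu(n)=O(n)$, and Lemma~\ref{crit}(ii) applies.
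\end{proof}

Among $F$-pure domains, the Bernstein algebras found in \cite{AHJNTW} are therefore the only ones.

\begin{corollary}
Let $R$ be an $F$-pure graded domain over a perfect field of prime characteristic. The following are equivalent.
\begin{enumerate}
\item[(i)] The ring $D_R$ is simple.
\item[(ii)] The ring $R$ is a Bernstein algebra.
\item[(iii)] The ring $R$ is strongly $F$-regular and has FFRT.
\end{enumerate}
\end{corollary}

\begin{proof}
The implication (iii)$\Rightarrow$(ii) is \cite[Corollary~6.10]{AHJNTW}, and (ii)$\Rightarrow$(i) holds by definition. Assume (i). Then $R$ has FFRT by Theorem~\ref{Bp}, and it is $D$-simple by Lemma~\ref{crit}(i). An $F$-finite $F$-pure domain that is $D$-simple is strongly $F$-regular \cite[Theorem~2.2]{Smi}.
\end{proof}

Our last example shows that, in prime characteristic, $D$-simplicity cannot replace the simplicity of $D_R$ in Theorem~\ref{B}.

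\begin{example}
Singh and Swanson \cite[Theorem~5.1]{SS} construct a strongly $F$-regular graded hypersurface $R$ that has a local cohomology module with infinitely many associated primes. This ring is $D$-simple \cite{Smi}, but it is not a Bernstein algebra \cite[Example~6.12]{AHJNTW}. By Theorem~\ref{Bp}, the ring $D_R$ is not simple.
\end{example}

\end{document}
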